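\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Periodic Solutions without Decay]{Periodic Solutions without Decay for Genuinely Nonlinear Hyperbolic Systems of Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether genuine nonlinearity forces the space-periodic solutions of a strictly hyperbolic system of conservation laws to decay to their mean, as it does for one or two equations. We show that it does not, even for small solutions of systems with a strictly convex entropy. Suppose that three characteristic fields interact with one another sufficiently more strongly than with themselves, and that the speeds satisfy a generic condition. Then there are classical solutions of arbitrarily small amplitude which are periodic in space, and periodic in time up to a translation. Thus shock formation, decay, and compactness all fail. The result applies to planar isentropic magnetohydrodynamics. For three equations, the interaction condition is necessary up to the value of an absolute constant. The proof is a Nash--Moser iteration in which the transversality of the characteristic fields compensates for the small divisors.
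\end{abstract}
\maketitle

\section{Introduction}

We are concerned with the large-time behavior of space-periodic solutions of the system
\begin{equation}\label{CL}
\p_tu+\p_xf(u)=0,\qquad u(t,x)\in\R^n,\qquad u(t,x+P)=u(t,x).
\end{equation}
The flux $f$ is $C^\infty$ near a state $u_*$, and $f'(u)$ has distinct real eigenvalues $\lambda_1,\dots,\lambda_n$, labelled in any order. The left and right eigenvectors satisfy $\ell_j\cdot r_k=\delta_{jk}$. The system is \emph{genuinely nonlinear} if
\[
c_j:=\ell_j\cdot f''(r_j,r_j)=r_j\cdot\nabla\lambda_j\ne0,\qquad j=1,\dots,n.
\]

A guiding principle in this subject is that nonlinearity destroys oscillations: it makes the solution operator compact, and it drives periodic solutions to their mean. Chen and Perthame \cite{CP} proved the decay for scalar degenerate parabolic-hyperbolic equations under a nonlinearity-diffusivity condition, and Panov \cite{Pa} later found the exact condition. For genuinely nonlinear systems of two equations, small periodic solutions form shocks (Lax \cite{La}) and decay like $1/t$ (Glimm and Lax \cite{GL}; see also \cite{Da1}), and compactness theorems go back to DiPerna \cite{Di}. Chen and Frid \cite{CF} showed that, for systems of any size with a strictly convex entropy, compactness implies decay. For $n\ge3$, John \cite{Jo} proved that genuine nonlinearity forces the breakdown of small solutions with compact support. To our knowledge, it has remained open whether it forces breakdown, decay, or compactness for periodic solutions of systems with a convex entropy.

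We answer these questions in the negative. Let $n\ge3$ and single out three fields. Whenever the indices $j,k,l$ occur together, they form a cyclic permutation of $1,2,3$. Set
\[
h_j:=\ell_j\cdot f''(r_k,r_l),\qquad \kappa_j:=\lambda_k-\lambda_l,\qquad R:=\kappa_1/\kappa_2 .
\]

\begin{theorem}[Main theorem]\label{main}
There is an absolute constant $\rho_0>0$ with the following property. Assume that the strong interaction condition
\begin{equation}\label{H1}
|c_1c_2c_3|<\rho_0\,|h_1h_2h_3|
\end{equation}
holds at $u_*$, and that the speeds at $u_*$ satisfy
\begin{equation}\label{H2}
\nabla R\ne0,\qquad R\,\frac{\lambda_j-\lambda_1}{\lambda_j-\lambda_2}\notin{\mathbb Q}\quad\text{for }4\le j\le n.
\end{equation}
Fix an integer $r\ge2$. Then, for every state $u_\circ$ close enough to $u_*$ with $R(u_\circ)\in{\mathbb Q}$, there are $P,C>0$ such that, for every sufficiently small $\ve>0$, problem \eqref{CL} has a solution $u\in C^r(\R^2)$ with
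\begin{equation}\label{nodecay}
\|u-u_\circ\|_{C^r(\R^2)}\le C\ve,\qquad
\frac1P\int_0^P|u(t,x)-\bar u|\,dx\ge\frac{\ve}{C}\quad\text{for all }t\in\R,
\end{equation}
where $\bar u$ is the mean of $u$. Moreover, $u(t+T,x+X)=u(t,x)$ for some $T>0$ and $X\in\R$.
\end{theorem}

These solutions conserve every entropy. When there is a strictly convex entropy, weak-strong uniqueness \cite{Da2} applies to them, so decay cannot be restored by selecting another entropy solution with the same data. The rescaled solutions $u(mt,mx)$ have amplitude $O(\ve)$ and converge weakly to $\bar u$ as $m\to\infty$. By \eqref{nodecay}, no subsequence converges in $L^1_{\rm loc}$. Hence no compactness theorem holds for these systems, however small the oscillation.

Condition \eqref{H1} is open, does not depend on the normalization of the eigenvectors, and is compatible with genuine nonlinearity. We give a model example and a physical one.

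\begin{corollary}\label{examples}
{\rm (i)} If $0<|c|^3<\rho_0$, the symmetric system
\begin{equation}\label{model}
\p_tu_j+\p_x\Big((j-2)u_j+\frac c2u_j^2+u_ku_l\Big)=0,\qquad j=1,2,3,
\end{equation}
is strictly hyperbolic and genuinely nonlinear near $0$, has the entropy $|u|^2$, and satisfies the conclusion of Theorem \ref{main} with $u_\circ=0$.

{\rm (ii)} Consider planar isentropic magnetohydrodynamics in Lagrangian coordinates, with $p(v)=v^{-\gamma}$ and $\gamma\ge1$:
\begin{equation}\label{MHD}
\begin{aligned}
\p_tv-\p_xw_1&=0,&\qquad \p_tw_1+\p_x\big(p(v)+\tfrac12B^2\big)&=0,\\
\p_t(vB)-\p_xw_2&=0,& \p_tw_2-\p_xB&=0 .
\end{aligned}
\end{equation}
Every state with $B=0$, $v>0$, and $\gamma v^{-\gamma}\ne1$ has a neighborhood in which \eqref{MHD} is strictly hyperbolic, has a strictly convex entropy, and is genuinely nonlinear in all four fields wherever $B\neq0$. The conclusion of Theorem \ref{main} holds for a dense set of states $u_\circ$ in this neighborhood.
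\end{corollary}

For three equations, the only possible improvement of \eqref{H1} is in the constant.

\begin{theorem}\label{rigid}
Let $n=3$ and $|c_1c_2c_3|>|h_1h_2h_3|$ at $u_*$. Then every solution $u\in C^2(\R^2)$ with bounded gradient and with values in a sufficiently small neighborhood of $u_*$ is constant.
\end{theorem}

We do not determine the best constant between $\rho_0$ and $1$, and we do not study the stability of the solutions.

\smallskip
The mechanism is the three-wave resonance of Majda and Rosales \cite{MR}. For non-isentropic gas dynamics, their asymptotic equations have waves that never break. These were found by Majda, Rosales, and Schonbek \cite{MRS} and by Pego \cite{Pe}; see also the computations in \cite{SR}. The closest result to ours is that of Temple and Young \cite{TY}, who construct exact time-periodic solutions of the non-isentropic Euler equations. In all these works one field is linearly degenerate, and it provides a frozen medium that disperses the sound waves. Other non-decaying solutions, for special model systems, appear in \cite{GR,Yo}, and resonant amplification is shown in \cite{JMR}. In Theorem \ref{main} there need be no frozen medium. Each of the three waves would break if it were alone, and it is kept smooth by the other two.

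\smallskip
Passing from asymptotic profiles to exact solutions is a quasilinear small divisor problem, with one family of divisors for each characteristic field. We borrow several known devices: the iteration scheme and the auxiliary parameters of Moser \cite{Mo1,Mo2}, the straightening of transport operators as in \cite{IPT}, the use of badly approximable frequencies as in \cite{BP}, and the nested intervals of Schmidt \cite{Sc}. With such frequencies, inverting one transport operator costs exactly one derivative. The main observation is that this derivative may be taken along \emph{any other} characteristic field. The coupling between different fields then costs no derivative at all.

\smallskip
Section 2 constructs the profiles and reformulates the problem on a torus. Section 3 inverts the linearized operator uniformly in the amplitude. Theorem \ref{main} is proved in Section 4, and the other two statements in Section 5.

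\section{Resonant Profiles and Characteristic Formulation}

Let $\T=\R/2\pi\Z$. On $\T^2$ we use the coordinates $\theta=(\theta_1,\theta_2)$ and put $\theta_3=-\theta_1-\theta_2$. The mean value is $\av{\cdot}$ and the $H^s$ norm is $\|\cdot\|_s$. The words even and odd refer to $\theta\mapsto-\theta$. Convolution on $\T$ is taken with respect to $d\theta/2\pi$.

\subsection{The profiles}
With $c_j,h_j$ evaluated at $u_*$, travelling waves of the equations of \cite{MR} satisfy
\begin{equation}\label{profile}
\sigma_jV_j+\frac{c_j}2\big(V_j^2-\av{V_j^2}\big)+h_j\,V_k*V_l=0\quad\text{on }\T,\qquad j=1,2,3 .
\end{equation}

\begin{lemma}\label{prof}
There is an absolute constant $\rho_0>0$ such that, under \eqref{H1}, the following holds for $\sigma$ near some $\sigma^*\in\R^3$. System \eqref{profile} has a solution $V(\sigma)$, depending smoothly on $\sigma$, whose components are smooth, even, nonzero, and of mean zero, and:

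{\rm (i)} $\sigma_j+c_jV_j$ vanishes nowhere;

{\rm (ii)} the linearization of \eqref{profile} in $V$ is injective on even $H^1$ functions of mean zero;

{\rm (iii)} the harmonic means $\alpha_j=\av{(\sigma_j+c_jV_j)^{-1}}^{-1}$ define a local diffeomorphism $\sigma\mapsto(\alpha_1,\alpha_2,\alpha_3)$.
\end{lemma}

\begin{proof}
Choose $\tilde c_j>|c_j|$ with $\tilde c_1\tilde c_2\tilde c_3<\rho_0|h_1h_2h_3|$, and set
\[
A_j=|h_j/\tilde c_j|^{1/3},\qquad \sigma_j^*=-\frac{h_jA_kA_l}{2A_j},\qquad V_j=A_jw_j,\qquad\sigma_j=\sigma_j^*\varsigma_j .
\]
Then \eqref{profile} becomes
\[
\varsigma_jw_j+\frac{\delta_j}2\big(w_j^2-\av{w_j^2}\big)=2\,w_k*w_l,\qquad \delta_j=\frac{c_jA_j}{\sigma_j^*},\quad |\delta_j|<2\rho_0^{1/3}.
\]
For $\delta=0$ and $\varsigma=(1,1,1)$, a solution is $w_1=w_2=w_3=\cos$. The linearization in $w$ is the identity on the harmonics of order at least two. On the first harmonic it is $\dot w\mapsto(\dot w_j-\dot w_k-\dot w_l)_j$, with eigenvalues $2,2,-1$. The implicit function theorem in $H^1$ gives a solution satisfying (i) and (ii) for $(\varsigma,\delta)$ in an absolute neighborhood. For $\delta=0$ the harmonic mean of $\varsigma_j+\delta_jw_j$ is $\varsigma_j$, so (iii) holds for small $\delta$. This fixes $\rho_0$. Smoothness in $(\theta,\sigma)$ follows by induction from (i), since $H^s*H^1\subset H^{s+1}$.
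\end{proof}

\subsection{The equations on the torus}
We allow an affine change of the speeds. If $u$ solves
\begin{equation}\label{CL2}
\p_tu+\big(\nu f'(u)+\nu'\big)\p_xu=0,
\end{equation}
then $u(t/\nu,\,x+\nu't/\nu)$ solves \eqref{CL}. Put $\Lambda_j(\bar u,\nu,\nu')=\nu\lambda_j(\bar u)+\nu'$, and let $L:\R^{n+2}\to\R^n$ be the differential of $\Lambda$ at $(u_*,1,0)$. No row of $L$ vanishes. The first three rows are independent: a relation among them must have coefficients proportional to the $\kappa_j$, whereas
\begin{equation}\label{gradR}
\sum_{j\le3}\kappa_j\nabla\lambda_j=\kappa_2^2\,\nabla R\ne0 .
\end{equation}
Fix $\zeta^*$ with $(L\zeta^*)_j=\sigma_j^*$ for $j\le3$. Let $\alpha_j^*=\alpha_j(\sigma^*)\neq0$ for $j\le3$, and $\alpha_j^*=(L\zeta^*)_j$ for $j\ge4$.

A \emph{datum} is a point $\dd=(\ve,u_\circ,\alpha,\zeta)$ near $\dd_*=(0,u_*,\alpha^*,\zeta^*)$, with $\ve>0$. It determines
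\[
(\bar u,\nu,\nu')=(u_\circ,1,0)+\ve\zeta,\qquad
\theta_j=\kappa_j(u_\circ)\big(x-\lambda_j(u_\circ)t\big),\quad j=1,2,3 .
\]
These three phases add up to zero. Thus $\p_t=\omega\cdot\nabla_\theta$ and $\p_x=\kappa\cdot\nabla_\theta$ become independent constant vector fields on $\T^2$. For $1\le j\le n$, set
\[
\mu_j=\lambda_j(u_\circ)+\ve\alpha_j,\qquad D_j=\p_t+\mu_j\p_x,\qquad D_j(\xi)=(\omega+\mu_j\kappa)\cdot\xi .
\]
The number $\mu_j$ will be the mean speed of the $j$-characteristics.

\begin{definition}
Let $K$ be a constant, to be fixed in Section 4. A datum is \emph{admissible} if
\begin{equation}\label{adm}
\frac{\ve}{|D_j(\xi)|}\le K\big(|\xi|^{-1/2}+\ve|\xi|\big)\qquad\text{for all }\xi\in\Z^2\setminus\{0\},\ 1\le j\le n .
\end{equation}
This condition does not involve $\zeta$.
\end{definition}

For an admissible datum, let $G_j=\ve D_j^{-1}$ on functions of mean zero, and $G_j1=0$. This operator reverses parity and maps $H^{s+1}$ to $H^s$, uniformly in $\dd$.

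The unknown is $Z=(V,\chi,\beta)$, where $V,\chi:\T^2\to\R^n$ are even and of mean zero, and $\beta\in\R^n$. With $u=\bar u+\ve\sum_kV_kr_k(\bar u)$, define
\[
a_j(V)=\nu\,\frac{\lambda_j(u)-\lambda_j(\bar u)}{\ve},\qquad
b_{jk}(V)=\frac{\ell_j(u)\cdot r_k(\bar u)}{\ve\,\ell_j(u)\cdot r_j(\bar u)}\quad(k\ne j),\qquad b_{jj}=0 .
\]
These are smooth functions of $(V,\ve,\bar u,\nu)$ up to $\ve=0$. Define also
\begin{equation}\label{qm}
q_j=1+\p_xG_j\chi_j,\qquad m_j=-\chi_j/q_j,\qquad X_j=D_j+\ve m_j\p_x .
\end{equation}
We shall see that $X_j$ is conjugate to $D_j$ whenever $q_j>0$. Finally, let $\F=\F_\dd=(\F^1,\F^2)$ be given by
\begin{equation}\label{F}
\begin{aligned}
\F^1_j(Z)&=V_j+G_j\Big[m_j\p_xV_j+\sum_kb_{jk}(V)X_jV_k\Big],\\
\F^2_j(Z)&=m_j-\beta_j-a_j(V).
\end{aligned}
\end{equation}
Both components are even, and $\F^1$ has mean zero. The bracket is odd, so
\[
D_j\F^1_j=X_jV_j+\ve\sum_kb_{jk}X_jV_k .
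\]
Thus $\F^1=0$ means that $\ell_j(u)\cdot X_ju=0$ for all $j$. Suppose that also $\F^2=0$ and
\begin{equation}\label{close}
\alpha+\beta=\ve^{-1}\big(\Lambda(\bar u,\nu,\nu')-\lambda(u_\circ)\big).
\end{equation}
Then $X_j=\p_t+(\nu\lambda_j(u)+\nu')\p_x$, and $u$ solves \eqref{CL2}. We shall first solve $\F=0$ for all admissible data near $\dd_*$, and then choose the datum so that \eqref{close} holds.

\subsection{The limit problem}
For $j\le3$, let $\Pi_j$ be the orthogonal projection onto the functions of $\theta_j$ with mean zero. On its range, $D_j=\ve\alpha_j\p_x$. At every other nonzero frequency, $D_j(\xi)$ has a nonzero limit as $(\ve,u_\circ)\to(0,u_*)$. By \eqref{H2}, the same is true for $j\ge4$ and all $\xi\ne0$. Hence the symbol of $G_j$ converges pointwise to that of
\[
G_j^0=(\alpha_j\p_x)^{-1}\Pi_j\quad(j\le3),\qquad G_j^0=0\quad(j\ge4).
\]
By \eqref{adm}, the convergence holds in the operator norm from $H^{s+2}$ to $H^s$. Let $\F_{0,\alpha}$ be defined by \eqref{qm} and \eqref{F} with $\ve=0$, $u_\circ=u_*$, and $G_j=G_j^0$.

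Write $H_{jik}=\ell_j\cdot f''(r_i,r_k)$. Differentiating $f'r_k=\lambda_kr_k$ gives
\begin{equation}\label{eig}
r_i\cdot\nabla\lambda_j=H_{jij},\qquad (r_i\cdot\nabla\ell_j)\cdot r_k=\frac{H_{jik}}{\lambda_j-\lambda_k}\quad(k\ne j).
\end{equation}
At $\ve=0$, the functions $a_j$ and $b_{jk}$ are linear in $V$, with these coefficients.

The equation $\F^1_{0,\alpha}=0$ forces $V_j=V_j(\theta_j)$ for $j\le3$ and $V_j=0$ for $j\ge4$. Then $D_jV_k=(\lambda_j-\lambda_k)\p_xV_k$. If $m_j=\beta_j+a_j(V)$, the bracket in \eqref{F} equals
\[
\p_x\Big(\beta_jV_j+\frac12\sum_{i,k}H_{jik}V_iV_k\Big).
\]
Any two of the three phases are coordinates on $\T^2$. Hence $\Pi_j$ annihilates every product here except $V_j^2$ and $V_kV_l$, and $\Pi_j(V_kV_l)=V_k*V_l$ by evenness. So $\F^1_{0,\alpha}=0$ reduces to \eqref{profile} with $\sigma_j=\alpha_j+\beta_j$.

For $\alpha$ near $\alpha^*$, take $\sigma$ from Lemma \ref{prof}(iii), let $V=V(\sigma)$, and put
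\[
\beta_j=\sigma_j-\alpha_j,\quad q_j=\frac{\alpha_j}{\sigma_j+c_jV_j}\quad(j\le3),\qquad \beta_j=0,\quad q_j=1\quad(j\ge4).
\]
Then $q_j>0$ and $\av{q_j}=1$. Set $\chi_j=-q_j(\beta_j+a_j(V))$. For $j\le3$, the average of $\chi_j$ at fixed $\theta_j$ is $\alpha_j(q_j-1)$. So, for every $j$, we have $\av{\chi_j}=0$, and \eqref{qm} holds with $m_j=\beta_j+a_j(V)$.

We have obtained a smooth family of zeros $Z_0(\alpha)$ of $\F_{0,\alpha}$. Let $Z_*=(V^*,\chi^*,\beta^*)=Z_0(\alpha^*)$, and let $\mathsf M=\p\beta/\p\alpha$ at $\alpha^*$ along this family. Then
\begin{equation}\label{base}
\alpha^*+\beta^*=L\zeta^*,\qquad \|\F_\dd(Z_*)\|_s\to0\quad\text{as }\dd\to\dd_*,\ \text{for every }s .
\end{equation}
Here and below, such limits are taken over admissible data. The matrix $I+\mathsf M$ is block diagonal, with the invertible $3\times3$ block $\p\sigma/\p\alpha$ and an identity block.

We denote variations by dots. From \eqref{qm}, $q_j^2\dot m_j=\chi_j\dot q_j-q_j\dot\chi_j$. Since $\p_xG_j$ is symmetric and $\av{\dot\chi_j}=0$, this gives
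\begin{equation}\label{constraint}
\av{q_j^2\dot m_j}=0,
\end{equation}
both for $\ve>0$ and in the limit problem. Note also that $\F^1$ depends on $Z$ only through $(V,m)$.

\begin{lemma}\label{kernel}
Consider the limit problem at $\alpha^*$ and $Z_*$. Let $\dot V\in H^2$ be even and of mean zero, $\dot\beta\in\R^n$, and $\dot m_j=\dot\beta_j+a_j(\dot V)$. If $(\dot V,\dot m)$ satisfies \eqref{constraint} and the linearization of $\F^1=0$, then $\dot V=0$ and $\dot\beta=0$.
\end{lemma}

\begin{proof}
By the computation above, $\dot V_j=0$ for $j\ge4$, and $(\dot V_j(\theta_j))_{j\le3}$ solves the linearization of \eqref{profile} with $\dot\sigma_j=\dot\beta_j$. By Lemma \ref{prof}(ii), it is the derivative of $V(\sigma)$ in the direction $\dot\sigma$. The derivative of $\alpha_j(\sigma)$ in that direction is
\[
\av{q_j^2(\dot\sigma_j+c_j\dot V_j)}=\av{q_j^2\dot m_j}=0 .
\]
So $\dot\sigma=0$ by Lemma \ref{prof}(iii), and $\dot V=0$. Now \eqref{constraint} gives $\dot\beta=0$.
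\end{proof}

\section{Inversion of the Linearized Operator}

Set $d=20$; this number bounds all the losses of derivatives below. The constants may depend on $K$ and on the range of Sobolev indices, but not on the datum.

\begin{proposition}\label{inverse}
For every integer $S\ge d$ there are $\eta,C>0$ with the following property. Let $\dd$ be admissible, let $Z$ be smooth, and assume $|\dd-\dd_*|+\|Z-Z_*\|_d\le\eta$. Let $F=(F^1,F^2)$ be smooth and even, with $\av{F^1}=0$. Then $\F_\dd'(Z)\dot Z=F$ has a unique solution $\dot Z\in H^d$, and
\begin{equation}\label{tame}
\|\dot Z\|_s\le C\big(\|F\|_{s+d}+\|Z\|_{s+d}\|F\|_d\big)\qquad\text{for integers }d\le s\le S .
\end{equation}
\end{proposition}

\begin{proof}
For integers $2\le s\le S+2$, put
\[
\varpi_s=1+\|Z\|_{s+10},\qquad [\varphi]_s=\|\varphi\|_s+\varpi_s\|\varphi\|_2 .
\]
We use the standard tame inequalities for products, compositions, and inverse maps (see \cite{Ha,Mo1}), in particular
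\begin{align*}
\|a\varphi\|_s&\le C\big(\|a\|_{C^0}\|\varphi\|_s+\|a\|_{C^s}\|\varphi\|_0\big),\\
\|\varphi\circ\Phi^{\pm1}\|_s&\le C\big(\|\varphi\|_s+\|\nabla\Phi\|_{C^{s-1}}\|\varphi\|_1\big),
\end{align*}
where $\Phi$ is a diffeomorphism with $\nabla\Phi^{\pm1}$ bounded. Every coefficient and diffeomorphism below has $C^{s+1}$ norm at most $C\varpi_s$, and $\varpi_2\le C$. So the corresponding multiplications and compositions are uniformly bounded for $[\,\cdot\,]_s$.

\medskip
{\em 1. Straightening.} For small $\eta$, the functions $q_j$ are uniformly positive. The map
\[
\Phi_j(\theta)=\theta+(G_j\chi_j)(\theta)\,\kappa
\]
has Jacobian $q_j$ and degree one, so it is an odd diffeomorphism of $\T^2$. By \eqref{qm},
\[
X_j\Phi_j=\omega+\mu_j\kappa+\ve(m_jq_j+\chi_j)\kappa=\omega+\mu_j\kappa .
\]
Hence
\[
X_j(\varphi\circ\Phi_j)=(D_j\varphi)\circ\Phi_j,\qquad \p_x(\varphi\circ\Phi_j)=q_j\,(\p_x\varphi)\circ\Phi_j .
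\]
The operator $\G_j\varphi=\big(G_j(\varphi\circ\Phi_j^{-1})\big)\circ\Phi_j$ reverses parity, loses one derivative uniformly in $\dd$, and satisfies
\begin{equation}\label{XG}
X_j\G_j\varphi=\G_jX_j\varphi=\ve\big(\varphi-\av{q_j\varphi}\big),\qquad\av{q_j\G_j\varphi}=0 .
\end{equation}

\smallskip
{\em 2. The transversal estimate.} Split $G_j=G_j^\flat+G_j^\sharp$, where $G_j^\flat$ keeps the finitely many frequencies with $\ve|\xi|\le|\xi|^{-1/2}$. Split $\G_j$ accordingly. The symbol of $G_j^\flat$ is at most $2K|\xi|^{-1/2}$, so for every $\iota>0$,
\begin{equation}\label{flat}
[\G_j^\flat\varphi]_s\le\iota[\varphi]_s+C_\iota\varpi_s\|\varphi\|_0 .
\end{equation}
We claim that, for any $k\neq j$,
\begin{equation}\label{sharp}
[\G_j^\sharp\varphi]_s\le C\ve\big([\varphi]_s+[X_k\varphi]_s\big).
\end{equation}
By strict hyperbolicity, $\psi=q_j^{-1}\big(\mu_k-\mu_j+\ve(m_k-m_j)\big)^{-1}$ is a bounded coefficient, and
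\[
q_j^{-1}\p_x\varphi=\psi(X_k-X_j)\varphi=\psi X_k\varphi+(X_j\psi)\varphi-X_j(\psi\varphi).
\]
Thus $\tilde\varphi=\varphi\circ\Phi_j^{-1}$ satisfies $\p_x\tilde\varphi=\varphi_1-D_j\varphi_2$, where
\[
[\varphi_1]_s+[\varphi_2]_s\le C\big([\varphi]_s+[X_k\varphi]_s\big).
\]
At frequencies with $|D_j(\xi)|\ge1$, the symbol of $G_j^\sharp$ is at most $\ve$. At those with $|D_j(\xi)|<1$, it is at most $2K\ve|\xi|\le C\ve(1+|\kappa\cdot\xi|)$, and there
\[
|\kappa\cdot\xi|\,|\widehat{\tilde\varphi}(\xi)|\le|\widehat{\varphi_1}(\xi)|+|\widehat{\varphi_2}(\xi)| .
\]
This proves \eqref{sharp}. Moreover, $D_jG_j^\flat$ and $D_jG_j^\sharp$ are $\ve$ times Fourier projections, so
\begin{equation}\label{along}
[X_j\G_j^\flat\varphi]_s+[X_j\G_j^\sharp\varphi]_s\le C\ve[\varphi]_s .
\end{equation}

\smallskip
{\em 3. Reduction to a transport system.} After subtracting $(F^1,0,0)$ from $\dot Z$, we may assume that $F^1_j=G_jg_j$ with $g_j$ odd. This costs one derivative of $F$.

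From \eqref{qm} we get $X_jG_j\dot\chi_j=-\ve q_j\dot m_j$. By \eqref{XG}, every even $\dot m_j$ satisfying \eqref{constraint} therefore comes from exactly one $\dot\chi_j$, namely
\begin{equation}\label{chidot}
\dot\chi_j=-q_j\dot m_j+m_j\p_x\G_j(q_j\dot m_j).
\end{equation}
The second linearized equation is thus equivalent to \eqref{chidot} together with
\begin{equation}\label{mdot}
\dot m_j=\dot\beta_j+a_j'(V)\dot V+F_j^2,\qquad
\dot\beta_j=-\frac{\av{q_j^2(a_j'(V)\dot V+F_j^2)}}{\av{q_j^2}} .
\end{equation}
The first linearized equation is equivalent to $\av{\dot V}=0$ and
\begin{multline*}
X_j\dot V_j+\ve\sum_kb_{jk}X_j\dot V_k+\ve\dot m_j\Big(\p_xV_j+\ve\sum_kb_{jk}\p_xV_k\Big)\\
+\ve\sum_k(b_{jk}'\dot V)X_jV_k=\ve g_j .
\end{multline*}
Insert \eqref{mdot}, absorb the terms containing $F^2$ into $g$, and put $z=(I+\ve b)\dot V$. We obtain
\[
X_jz_j+\ve\sum_kE_{jk}z_k+\ve e_j\av{n_j\cdot z}=\ve g_j,
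\]
with odd coefficients $E_{jk},e_j$ and even vectors $n_j$, all bounded uniformly in $\ve$.

By parity, $\av{q_jE_{jj}}=0$. So the substitution $y_j=\exp(\G_jE_{jj})z_j$ removes the diagonal term. Write $\dot V=Qy$, where $Q$ and $Q^{-1}$ are uniformly bounded. Keeping the same names for the new coefficients and right-hand side, we must solve
\[
X_jy_j+\ve\sum_{k\ne j}E_{jk}y_k+\ve e_j\av{n_j\cdot y}=\ve g_j,\qquad\av{Qy}=0 .
\]
By \eqref{XG}, these two conditions together are equivalent to
\begin{equation}\label{fred}
y_j+\sum_{k\ne j}\G_j(E_{jk}y_k)+\av{n_j\cdot y}\G_je_j-\av{q_jy_j}+\av{(Qy)_j}=\G_jg_j .
\end{equation}
Indeed, they are recovered from \eqref{fred} by applying $X_j$ and by taking the mean against $q_j$.

\medskip
{\em 4. Fredholm property.} Let $Y^s$ be the Banach space of even $y$ with finite norm $\sum_j([y_j]_s+[X_jy_j]_s)$. Apply \eqref{sharp} and \eqref{along} to $\varphi=E_{jk}y_k$. They show that
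\[
y\mapsto\Big(\sum_{k\ne j}\G_j^\sharp(E_{jk}y_k)\Big)_j
\]
has norm at most $C\ve\le1/4$ on $Y^s$, if $\eta$ is small. The remaining terms on the left of \eqref{fred}, apart from the identity, have finite rank and smooth range. So \eqref{fred} is a Fredholm equation of index zero on $Y^s$, and its solutions in $Y^2$ belong to $Y^s$. Using \eqref{flat} with small $\iota$, and \eqref{along}, we also obtain
\begin{equation}\label{apriori}
\|y\|_s\le C\big(\|g\|_{s+1}+\varpi_{s+1}(\|g\|_3+\|y\|_0)\big).
\end{equation}

\smallskip
{\em 5. Conclusion.} We claim that $\|y\|_0\le C\|g\|_3$ for every solution, if $\eta$ is small. Otherwise there are sequences $\dd\to\dd_*$, $Z\to Z_*$ in $H^d$, and solutions with $\|y\|_0=1$ and $\|g\|_3\to0$. By \eqref{apriori}, $\dot V=Qy$ is bounded in $H^2$. A subsequence converges in $H^1$ to a nonzero limit in $H^2$.

Define $\dot m,\dot\beta$ by \eqref{mdot} with $F^2=0$. Then \eqref{constraint} holds, and $(\dot V,\dot m)$ satisfies the linearization of $\F^1=0$ up to an error that tends to zero. Passing to the limit in each Fourier coefficient contradicts Lemma \ref{kernel}.

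Hence \eqref{fred} is uniquely solvable, and $\|y\|_0$ can be dropped from \eqref{apriori}. Formulas \eqref{mdot} and \eqref{chidot} cost two more derivatives and give \eqref{tame}.
\end{proof}

\section{Solutions without Decay: Proof of Theorem \ref{main}}

The proof has four steps. The first two are valid for any fixed $K$.

\medskip
{\em 1. Iteration.} Fix an integer $s_1\ge\max(9d,r+2)$, and let $S=2s_1+10d$. We show that, for admissible $\dd$ near $\dd_*$, there is $Z(\dd)\in H^{s_1}$ with
\begin{equation}\label{sol}
\F_\dd(Z(\dd))=0,\qquad \|Z(\dd)-Z_*\|_{s_1}\to0\quad\text{as }\dd\to\dd_* .
\end{equation}
For $Z$ near $Z_*$ in $H^{3d}$, the definition \eqref{F} gives the uniform bounds
\begin{equation}\label{Fbounds}
\begin{gathered}
\|\F(Z)\|_s\le C(1+\|Z\|_{s+d}),\qquad\|\F'(Z)W\|_{2d}\le C\|W\|_{3d},\\
\|\F''(Z)(W,W)\|_{2d}\le C\|W\|_{3d}^2 .
\end{gathered}
\end{equation}
Let $J_N$ be the Fourier truncation to $|\xi|\le N$. Starting from $Z^{(0)}=Z_*$, define
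\[
W^{(i)}=\F'(Z^{(i)})^{-1}\F(Z^{(i)}),\qquad Z^{(i+1)}=Z^{(i)}-J_{N_i}W^{(i)},\qquad N_{i+1}=N_i^{3/2}.
\]
Put $\epsilon_i=\|\F(Z^{(i)})\|_{2d}$ and $B_i=1+\|Z^{(i)}\|_S$. Take $N_0=(\epsilon_0+\ve)^{-1/s_1}$, which tends to infinity as $\dd\to\dd_*$ by \eqref{base}.

As long as $Z^{(i)}$ stays near $Z_*$ in $H^{3d}$, Proposition \ref{inverse} gives $\|W^{(i)}\|_d\le C\epsilon_i$ and $\|W^{(i)}\|_{S-2d}\le CB_i$. By \eqref{Fbounds} and Taylor's formula,
\begin{gather*}
\|Z^{(i+1)}-Z^{(i)}\|_{s_1}\le CN_i^{s_1-d}\epsilon_i,\qquad B_{i+1}\le CN_i^{2d}B_i,\\
\epsilon_{i+1}\le CN_i^{5d-S}B_i+CN_i^{4d}\epsilon_i^2 .
\end{gather*}
For large $N_0$, induction gives
\[
B_i\le N_i^{5d},\qquad\epsilon_i\le N_i^{-s_1},\qquad\|Z^{(i+1)}-Z^{(i)}\|_{s_1}\le CN_i^{-d}.
\]
So the iterates stay within $CN_0^{-d}$ of $Z_*$ in $H^{s_1}$ and converge. This proves \eqref{sol}.

\medskip
{\em 2. Dependence on the datum.} Let $\dd,\tilde\dd$ be admissible, with the same $\ve$ and $u_\circ$. Write $Z,\tilde Z$ for the two solutions and $\Delta=|\tilde\alpha-\alpha|+|\tilde\zeta-\zeta|$. We claim that
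\begin{equation}\label{lip}
\tilde\beta-\beta=\mathsf M(\tilde\alpha-\alpha)+o(\Delta)\qquad\text{as }\dd,\tilde\dd\to\dd_* .
\end{equation}
Apart from the operators $G_j$, the map $\F$ depends on $(\alpha,\zeta)$ only through $(\ve\alpha,\ve\zeta)$, and smoothly. Furthermore,
\begin{equation}\label{resolvent}
\tilde G_j-G_j=-(\tilde\alpha_j-\alpha_j)\,G_j\p_x\tilde G_j .
\end{equation}
Hence $\|\F_\dd(\tilde Z)\|_{2d}=\|(\F_\dd-\F_{\tilde\dd})(\tilde Z)\|_{2d}\le C\Delta$. Put $W=\tilde Z-Z$. The bound $\|W\|_d\le C\|\F'(Z)W\|_{2d}$ from \eqref{tame} extends by density to $Z,W\in H^{s_1}$. With \eqref{Fbounds} and interpolation, it gives
\[
\|W\|_d\le C\Delta+C\|W\|_{3d}^2\le C\Delta+C\|W\|_d\|W\|_{5d}.
\]
Since $\|W\|_{5d}\to0$, we get $\|W\|_d\le C\Delta$ and $\|W\|_{3d}^2=o(\Delta)$.

Along any sequence of such pairs with $\Delta>0$, we may therefore assume that $W/\Delta\to\dot Z$ in $H^{d-1}$ and $(\tilde\alpha-\alpha)/\Delta\to\dot\alpha$. Divide $\F_{\tilde\dd}(\tilde Z)-\F_\dd(Z)=0$ by $\Delta$. Since $\p G_j^0/\p\alpha_j=-G_j^0\p_xG_j^0$, identity \eqref{resolvent} gives in the limit
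\[
\F_{0,\alpha^*}'(Z_*)\dot Z+\p_\alpha\F_{0,\alpha^*}(Z_*)\,\dot\alpha=0 .
\]
The derivative of $Z_0(\alpha)$ in the direction $\dot\alpha$ satisfies the same equation. Applying \eqref{constraint} and Lemma \ref{kernel} to the difference, we find $\dot\beta=\mathsf M\dot\alpha$. This proves \eqref{lip}.

\medskip
{\em 3. Admissible points on curves.} From now on we use maximum norms on the parameters. We claim that for each $M\ge1$ there is $K$ with the following property. Let $0<\varrho\le1$, and let $(\ve,u_\circ)$ be close enough to $(0,u_*)$, depending on $\varrho$. Let $\alpha(\tau)$, $|\tau|\le\varrho$, be a curve with
\begin{equation}\label{bilip}
|\alpha(\tau)-\alpha^*|\le\frac12\min_{j\le3}|\alpha_j^*|,\qquad
\frac1M\le\frac{|\alpha_j(\tau)-\alpha_j(\tau')|}{|\tau-\tau'|}\le M\quad(1\le j\le n).
\end{equation}
Then the curve contains an admissible point. It matters that $K$ does not depend on $\varrho$.

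For $\kappa\cdot\xi\ne0$, call $\mu_\xi=-\omega\cdot\xi/\kappa\cdot\xi$ a resonant speed. Two distinct resonant speeds satisfy
\[
|\mu_\xi-\mu_{\xi'}|=\frac{|\det(\omega,\kappa)|\,|\det(\xi,\xi')|}{|\kappa\cdot\xi|\,|\kappa\cdot\xi'|}\ge\frac{c_0}{|\xi|\,|\xi'|}.
\]
We construct nested closed intervals $I_i$ of lengths $l_i=2\varrho(3n+1)^{-i}$, starting from $I_0=[-\varrho,\varrho]$. At stage $i$, consider the $\xi$ with $|\xi|^2\le c_0/(4M\ve l_i)$. Their distinct resonant speeds are at least $4M\ve l_i$ apart, whereas $\mu_j(\tau)=\lambda_j(u_\circ)+\ve\alpha_j(\tau)$ varies by at most $M\ve l_i$ on $I_i$. So, for each $j$, at most one of these speeds comes within $\ve l_{i+1}/(2M)$ of $\mu_j(I_i)$. The set of $\tau$ at which this happens has diameter at most $l_{i+1}$, and it meets at most three of the $3n+1$ equal parts of $I_i$. Let $I_{i+1}$ be a part that meets none of these $n$ sets.

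Let $\tau$ be the common point of the $I_i$. Looking at the first stage at which a given $\xi$ is considered, we find
\[
|\mu_j(\tau)-\mu_\xi|\ge\gamma_0\min(\ve\varrho,|\xi|^{-2}),
\]
where $\gamma_0>0$ depends only on $c_0,M,n$. We have $|D_j(\xi)|=|\kappa\cdot\xi|\,|\mu_j-\mu_\xi|$ if $\kappa\cdot\xi\neq0$, and always $|\xi|\le C(|D_j(\xi)|+|\kappa\cdot\xi|)$. It follows that
\[
\frac{\ve}{|D_j(\xi)|}\le C\Big(\frac1{\varrho|\xi|}+\ve|\xi|\Big)\qquad\text{for all }\xi\ne0,
\]
with $C$ independent of $\varrho$. This is \eqref{adm} for $|\xi|\ge\varrho^{-2}$.

Finitely many $\xi$ remain. If $j\le3$ and $e^{i\xi\cdot\theta}$ is a function of $\theta_j$, then $\ve/|D_j(\xi)|=|\alpha_j\,\kappa\cdot\xi|^{-1}\le C/|\xi|$. In all other cases, $\ve/|D_j(\xi)|\to0$ as $(\ve,u_\circ)\to(0,u_*)$. The claim follows.

\medskip
{\em 4. Conclusion.} The first three rows of $(I+\mathsf M)^{-1}L$ are independent, and the others are rows of $L$. So no row vanishes, and we can choose $\dot\zeta$ such that $\dot\alpha=(I+\mathsf M)^{-1}L\dot\zeta$ satisfies $0<|\dot\alpha_j|\le1/2$ for all $j$. Put $M=2/\min_j|\dot\alpha_j|$, and fix $K$ by Step 3.

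For small $\varrho$, let $\mathcal A$ be the set of admissible $\alpha$ with $|\alpha-\alpha^*|\le\varrho$. Take $\zeta=\zeta^*+\tau\dot\zeta$ with $|\tau|\le\varrho$. By \eqref{base}, condition \eqref{close} for the solution $Z(\dd)$ reads
\begin{equation}\label{fix}
\alpha=\alpha^*+\tau\dot\alpha+e(\alpha,\tau),
\end{equation}
where $e$ is defined on $\mathcal A\times[-\varrho,\varrho]$ by
\[
(I+\mathsf M)e=\Big(\frac{\Lambda(\bar u,\nu,\nu')-\lambda(u_\circ)}{\ve}-L\zeta\Big)-\big(\beta(\dd)-\beta^*-\mathsf M(\alpha-\alpha^*)\big).
\]
The first bracket tends to zero in $C^1$, as a function of $\zeta$, when $(\ve,u_\circ)\to(0,u_*)$.

Let $\iota=1/(6M)$. By \eqref{lip}, we can fix $\varrho$ so small that $e$ is $\iota$-Lipschitz for all $(\ve,u_\circ)$ near $(0,u_*)$. Step 3, applied to arbitrarily short pieces of the line $\alpha^*+\tau\dot\alpha$, shows that $\mathcal A$ contains points tending to $\alpha^*$ as $(\ve,u_\circ)\to(0,u_*)$. At these points $e(\cdot,0)\to0$, by \eqref{sol}. So $|e|\le3\iota\varrho$ everywhere, once $(\ve,u_\circ)$ is close enough to $(0,u_*)$.

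Extend each component of $e$ to $\R^n\times[-\varrho,\varrho]$, keeping its Lipschitz constant and its bound. By the contraction principle, \eqref{fix} has a unique solution $\alpha(\tau)$ for each $\tau$. We have $|\alpha(\tau)-\alpha^*|\le\varrho$, and $\alpha(\tau)-\tau\dot\alpha$ is $\iota$-Lipschitz. Thus \eqref{bilip} holds, and Step 3 provides $\tau$ with $\alpha(\tau)\in\mathcal A$. At this point the extension agrees with the original $e$. So $\F_\dd(Z(\dd))=0$ and \eqref{close} hold together.

Consequently $u=\bar u+\ve\sum_kV_k(\theta)r_k(\bar u)$ is a $C^r$ solution of \eqref{CL2}. It is periodic with respect to a lattice in the $(t,x)$-plane. If $R(u_\circ)$ is rational, this lattice contains a vector $(0,P)$ that does not depend on $\ve$. The mean over a spatial period is conserved in time, so it equals the mean over $\T^2$, which is $\bar u$.

The upper bound in \eqref{nodecay} follows from \eqref{sol} and $|\bar u-u_\circ|\le C\ve$. For the lower bound, note that $\ell_1(\bar u)\cdot(u-\bar u)=\ve V_1$. If $\varrho$ and the neighborhood of $(0,u_*)$ were taken small enough, \eqref{sol} gives $|V_1-V_1^*(\theta_1)|\le\frac12\av{|V_1^*|}$ everywhere. So the spatial mean of $|V_1|$ is at least $\frac12\av{|V_1^*|}>0$ at every time. The change of variables from \eqref{CL2} to \eqref{CL} preserves all these properties, and Theorem \ref{main} is proved. \qed

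\section{Examples and Rigidity: Proofs of Corollary \ref{examples} and Theorem \ref{rigid}}

\begin{proof}[Proof of Corollary \ref{examples}]
(i) The flux in \eqref{model} is a gradient, so $|u|^2$ is an entropy. At $u=0$ we have $\lambda_j=j-2$, $c_j=c$, $h_j=1$, and $\p\lambda_j/\p u_i=c\,\delta_{ij}$. Hence \eqref{H1} holds and $R=-1/2$. The identity in \eqref{gradR} shows that $\nabla R\ne0$.

(ii) Put $z=vB$ and $W(v,z)=-\int^vp+z^2/(2v)$. Then \eqref{MHD} reads
\[
\p_t(v,z)=\p_xw,\qquad \p_tw=\p_x\nabla W(v,z),
\]
and $\frac12|w|^2+W$ is a strictly convex entropy. If $W''e=\lambda^2e$ with $|e|=1$, the eigenvectors for the speed $\lambda$ are $r=(e,-\lambda e)$ and $\ell=\frac12(e,-e/\lambda)$. Therefore
\[
\ell_j\cdot f''(r_i,r_k)=\frac{W'''(e_j,e_i,e_k)}{2\lambda_j}.
\]
At $z=0$ the matrix $W''$ is diagonal, with distinct entries $c_L^2=-p'(v)$ and $c_T^2=1/v$. Continue $c_L,c_T$ smoothly to small $z$, and label the speeds
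\[
(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=(-c_T,\,c_T,\,c_L,\,-c_L).
\]
Since $W_{zzz}=0$ and $W_{vzz}=-v^{-2}$, we have $c_1=c_2=0$ and $h_1h_2h_3\ne0$ at $z=0$. So \eqref{H1} holds in a neighborhood.

The fields $3$ and $4$ are genuinely nonlinear there, because $W_{vvv}=-p''\ne0$ at $z=0$. For the fields $1$ and $2$, the $v$-component of $e$ is $W_{vz}/(c_T^2-c_L^2)+O(z^3)$. Hence
\[
W'''(e,e,e)=\frac{3z}{v^4(c_T^2-c_L^2)}+O(z^3),
\]
which is nonzero for small $z\ne0$. Finally,
\[
R=\frac{c_T-c_L}{c_T+c_L},\qquad R\,\frac{\lambda_4-\lambda_1}{\lambda_4-\lambda_2}=-R^2 .
\]
At $z=0$ we have $c_L^2/c_T^2=\gamma v^{-\gamma}$, so $\nabla R\ne0$ in a neighborhood. The states $u_*$ with $R^2$ irrational are dense there, and the states $u_\circ$ with $R$ rational are dense near each of them. Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We use the decomposition of John \cite{Jo}. Let $p_j=\ell_j(u)\cdot\p_xu$ and $X_j=\p_t+\lambda_j(u)\p_x$. Then
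\[
X_ju=\sum_i(\lambda_j-\lambda_i)p_ir_i,\qquad X_jp_j=(X_j\ell_j)\cdot\p_xu-\ell_j\cdot f''(\p_xu,\p_xu).
\]
By \eqref{eig}, the terms $p_k^2$ and $p_l^2$ cancel, and
\[
X_jp_j=-c_jp_j^2+\Gamma_jp_kp_l+p_j\sum_{i\ne j}e_{ji}\,p_i,\qquad\Gamma_j=-\frac{\kappa_j^2}{\kappa_k\kappa_l}\,h_j,
\]
with smooth coefficients $e_{ji}(u)$.

At $u_*$ we have $|\Gamma_1\Gamma_2\Gamma_3|=|h_1h_2h_3|<|c_1c_2c_3|$. Choose $t_j>0$ with $t_1t_2t_3=1$ and $t_j^3>|\Gamma_j/c_j|$. After replacing $r_j$ by $t_jr_j$ and $\ell_j$ by $\ell_j/t_j$, we have $|\Gamma_j|<|c_j|$ at $u_*$ for each $j$.

Next choose constant covectors $\phi_j$ with $(\lambda_j-\lambda_i)\,\phi_j\cdot r_i=-e_{ji}$ at $u_*$ for $i\ne j$, and set
\[
P_j=p_j\exp\big(\phi_j\cdot(u-u_*)\big),\qquad M=\max_j\sup_{\R^2}|P_j|<\infty .
\]
For any $\iota>0$, if the neighborhood of $u_*$ is small enough, then
\[
|X_jP_j+c_j(u_*)P_j^2|\le\big(|\Gamma_j(u_*)|+\iota\big)M^2 .
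\]
Take $\iota\in(0,1)$ such that $(1-\iota)^2|c_j|\ge|\Gamma_j|+2\iota$ at $u_*$ for all $j$, and suppose that $M>0$. Wherever $|P_j|>(1-\iota)M$, the derivative $X_jP_j$ has the sign of $-c_j$ and modulus at least $\iota M^2$. Such a point exists for some $j$. Along the $j$-characteristic through it, $|P_j|$ then grows without bound in one of the two time directions. This contradicts $M<\infty$. Hence $M=0$, and $u$ is constant.
\end{proof}

\end{document}
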